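\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{Decomposing graphs of high minimum degree into large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For fixed $k$ and sufficiently large $n$, every $K_k$-divisible graph on $n$ vertices with minimum degree at least $(1-1/200k)n$ has a $K_k$-decomposition. We study this problem when $k$ may be as large as a power of $n$. We prove that there are absolute constants $c,C>0$ such that every $K_k$-divisible graph on $n\ge k^C$ vertices with minimum degree at least $(1-c/k^4)n$ has a $K_k$-decomposition. We also show that the exponent $4$ cannot be replaced by any number less than $2$. So for large cliques the decomposition threshold separates from the fractional threshold, and the result for fixed $k$ fails unless $n\ge\exp(k^{1/2-o(1)})$. Our main tool is a switch in a transversal design which exchanges two prescribed edges for two others while altering only $O(k)$ blocks.
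\end{abstract}

\maketitle

\section{Introduction}

A \emph{$K_k$-decomposition} of a graph $G$ is a partition of its edge set into copies of $K_k$. If one exists then $G$ is \emph{$K_k$-divisible}, that is, $\binom k2$ divides $e(G)$ and $k-1$ divides every degree. Wilson~\cite{Wilson} proved the converse for complete graphs whose order is large in terms of $k$.

\subsection{Cliques of fixed order}
Gustavsson~\cite{Gustavsson} and Keevash~\cite{Keevash} extended Wilson's theorem to graphs which are very nearly complete. Barber, K\"uhn, Lo and Osthus~\cite{BKLO} showed that a minimum degree of $(1-\Omega(k^{-2}))n$ is enough, by converting fractional decompositions into exact ones. Their method was refined by Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO}. Montgomery~\cite{Montgomery} proved that $\delta(G)\ge(1-1/100k)n$ forces a fractional $K_k$-decomposition, so by~\cite{GKLMO} the same bound is asymptotically sufficient for an exact one. This has the correct order in $k$, although the constant is unknown (see~\cite{DHLP}). For triangles, Delcourt and Postle~\cite{DP} recently obtained the exact bound $3n/4$ conjectured by Nash-Williams.

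\subsection{Cliques of growing order}
These decomposition theorems assume that $n$ is sufficiently large in terms of $k$. Even for $G=K_n$, the best bound that we know of in the literature is $n\ge\exp(O(k^7\log k))$, due to Keevash~\cite{KeevashShort}; see~\cite{Chang} for earlier work. Once $k$ is much larger than $\log n$, a random graph of density $1/2$ contains no $K_k$, so the usual semi-random route to an approximate decomposition is closed. Our main result shows that both the order and the minimum degree condition can nevertheless be taken polynomial in $k$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all $k\ge3$, every $K_k$-divisible graph $G$ on $n\ge k^C$ vertices with $\delta(G)\ge(1-c/k^4)n$ has a $K_k$-decomposition.
\end{theorem}

In particular, if $K_n$ is $K_k$-divisible and $n\ge\max\{k^C,k^4u/c\}$, then every partial Steiner system with block size $k$ on $u$ points extends to a Steiner system $S(2,k,n)$.

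\subsection{Dense graphs with no decomposition}
One might expect that $c/k^4$ can be improved to $c/k$, as for fixed $k$. Our second result shows that it cannot.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C'$ with the following property. Suppose that $k\ge3$, $n\ge k^4$, $K_n$ is $K_k$-divisible and
\[
\eta:=C'(\log n)^2(\log k)/k^2\le 1/20.
\]
Then some $K_k$-divisible graph $G$ on $n$ vertices with $\delta(G)\ge(1-\eta)n$ has no $K_k$-decomposition.
\end{theorem}

Thus the bound $(1-1/200k)n$, which is valid for fixed $k$, fails for values of $n$ as large as $\exp(\Omega(\sqrt{k/\log k}))$. By~\cite{Montgomery}, the graphs showing this have fractional decompositions. When $n$ is a large fixed power of $k$, the two theorems place the proportion of edges that may be missing at each vertex between $\Omega(k^{-4})$ and $k^{-2+o(1)}$. We have not determined the correct exponent, and we do not improve the known thresholds for fixed $k$.

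\section{Sketches of proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
The heart of the proof is a partite statement (Lemma~\ref{lem:partite}). We start with the linear decomposition of a complete $k$-partite graph and modify it so that it omits a given sparse graph $S$. We write the required change as a sum of signed $4$-cycles and realise each $4$-cycle by a switch involving $O(k)$ blocks (Section~\ref{sec:switch}). If $S$ has density $\eps$, the switches occupy a proportion $O(k^3\eps)$ of the blocks. They can be kept disjoint provided this is a small multiple of $1/k$, which explains the exponent $4$. Modifying an algebraic template is an idea of Keevash~\cite{Keevash}, and local trades in a structured Latin square were used for $k=3$ by Gustavsson~\cite{Gustavsson} and Bartlett~\cite{Bartlett}.

In Section~\ref{sec:approx} we deduce that graphs of high minimum degree have approximate decompositions whose leftover is far sparser than the graph of missing edges. This replaces the semi-random method. In Section~\ref{sec:balance} we obtain exact decompositions when $n/k$ is a power of a suitable prime, by covering the leftover inside the parts so that the rest satisfies the partite divisibility conditions. In Section~\ref{sec:main} we reduce to this case by one round of the iterative absorption method of~\cite{BKLO}.

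\subsection{Proof of Theorem~\ref{thm:lower}}
In Section~\ref{sec:lower} we show that there are fewer decompositions than graphs to be decomposed. The blocks through a vertex can be recovered from a small sample of them, in the spirit of the fingerprints of Kleitman and Winston~\cite{KW}.

\section{Notation and tools}

We identify graphs with the indicator vectors of their edge sets, so that they can be added and subtracted. If a graph is a sum of copies of $K_k$, then these copies decompose it. A \emph{packing} is a set of edge-disjoint copies of $K_k$, and its \emph{leftover} is the graph of uncovered edges. We count each vertex as one of its own non-neighbours, and write $\bar d(G):=|G|-\delta(G)$. We write $\|\cdot\|$ for the $\ell_1$-norm.

Until the end of Section~\ref{sec:main}, $p$ is a fixed prime in $[k,2k]$ and
\[
\eps:=c_0/k^4,
\]
where $c_0$ is a small absolute constant determined in Lemma~\ref{lem:partite}. We assume that $k$ is large in terms of $c_0$. Constants in $O(\cdot)$ are absolute and do not depend on $c_0$.

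We use the Chernoff--Hoeffding bounds, also for sampling without replacement~\cite{Hoeffding}, and the following results.
\begin{itemize}
\item For large $x$, the interval $[x,x+x^{2/3}]$ contains a prime~\cite{Ingham}.
\item If $r$ divides $|G|$ and $\bar d(G)\le|G|/r$, then $G$ has a $K_r$-factor~\cite{HS}.
\item Consider finitely many events determined by independent variables. Suppose that, for each event, the events sharing a variable with it (itself included) have total probability at most $1/8$. Then with positive probability none occurs. This is a form of the local lemma~\cite{AS}.
\end{itemize}

\begin{lemma}\label{lem:conc}
Let $Y_1,\dots,Y_m\in[0,b]$ be random variables revealed in turn, and suppose that the sum of their conditional expectations given the past is always at most $\mu$. Then $\mathbb P(\sum Y_i\ge2\mu)\le e^{-\mu/3b}$.
\end{lemma}

\begin{proof}
Since $2^y\le1+y$ on $[0,1]$, we have $\mathbb E\,2^{\sum Y_i/b}\le e^{\mu/b}$. Apply Markov's inequality.
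\end{proof}

\begin{lemma}\label{lem:partition}
Let $N$ be large and let $H$ be a graph on $sN\le N^3$ vertices. Put $\rho(v):=d_H(v)/s$, and let $\bar\rho$ be the average of $\rho$. Then $V(H)$ has a partition into classes of size $N$ such that, for every vertex $v$ and class $X$,
\[
|d_H(v,X)-\rho(v)|\le N^{2/3}\quad\text{and}\quad\Big|\sum_{x\in X}\rho(x)-N\bar\rho\Big|\le N^{5/3}.
\]
\end{lemma}

\begin{proof}
In a random partition each inequality fails with probability at most $2e^{-2N^{1/3}}$.
\end{proof}

\section{Switches}\label{sec:switch}

Let $N=p^e$ and $\Gamma:=\F_p^e$. Let $K$ be the complete $k$-partite graph whose parts $V_1,\dots,V_k$ are copies of $\Gamma$. The \emph{block} $(\alpha,\gamma)\in\Gamma^2$ is the clique with vertex $\alpha+i\gamma$ in $V_i$ for each $i$. Every edge $xy$ of $K$ lies in exactly one block, which we denote by $[x,y]$.

A \emph{line} is a set of $N$ blocks of the form $\{B+(sz,tz):z\in\Gamma\}$, where $(s,t)\in\F_p^2\setminus\{0\}$. Each block is on $p+1$ lines, and distinct lines share at most one block. The blocks containing a vertex $v$ form a line, the \emph{line of $v$}. If a line is not the line of a vertex of $V_j$, then its blocks have distinct vertices in $V_j$.

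A \emph{quadrilateral} is a signed graph
\[
Z=ab'+a'b-ab-a'b'
\]
with \emph{corners} $a,a'\in V_i$ and $b,b'\in V_j$, where $i\ne j$. It is \emph{proper} if $a'-a$ and $b'-b$ are linearly independent. Given $z\in V_j$, consider the following lists of blocks, where $s$ ranges over $\F_p$ and the vertex in $V_i$ is written first:
\begin{align*}
\cT_0&:\quad[a,\,z+s(a'-a)],\quad[a',\,z+s(a'-a)];\\
\cT_1&:\quad[a+s(b-z),\,b],\quad[a+s(b-z),\,z];\\
\cT_2&:\quad[a'+s(b'-z),\,b'],\quad[a'+s(b'-z),\,z].
\end{align*}
The entry $[a,z]$ occurs in both $\cT_0$ and $\cT_1$, and $[a',z]$ occurs in both $\cT_0$ and $\cT_2$. The \emph{switch} $\cS_Z(z)$ is the combined list of $6p-2$ blocks in which these two entries are taken only once.

\begin{lemma}\label{lem:switch}
$Z+\sum_{B\in\cS_Z(z)}B$ is a sum of copies of $K_k$.
\end{lemma}

\begin{proof}
For $l\ne i$, the vertices in $V_l$ of the first $p$ blocks of $\cT_0$ run through a coset of $\F_p(a'-a)$, and those of the other $p$ blocks run through the same coset. So exchanging $a$ and $a'$ throughout $\cT_0$ does not change the sum of its blocks. The same holds for exchanging $b$ and $z$ throughout $\cT_1$, and $b'$ and $z$ throughout $\cT_2$.

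Perform all three exchanges on $\cS_Z(z)$, so that each of the two shared entries is altered in two places. Write $B(x,y)$ for the clique obtained from $[a,z]$ by putting $x$ in $V_i$ and $y$ in $V_j$. Making the two alterations to $[a,z]$ together rather than separately changes the sum by
\[
B(a',b)-B(a',z)-B(a,b)+B(a,z)=a'b-a'z-ab+az.
\]
For $[a',z]$ the corresponding change is $ab'-az-a'b'+a'z$. These add up to $Z$.
\end{proof}

The entries $[a,b]$ and $[a',b']$, which contain the negative edges of $Z$, do not depend on $z$. We call them \emph{fixed} and the other entries \emph{moving}. The following properties can be read off from the lists.
\begin{itemize}
\item[(S1)] As $z$ runs through $V_j$, each moving block runs bijectively through a line. For each corner, at most $p$ of them run through the line of that corner. The others run through $p-1$ distinct lines containing $[a,b]$ and $p-1$ distinct lines containing $[a',b']$.
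\item[(S2)] If $Z$ is proper, any two moving blocks coincide for at most one $z$.
\end{itemize}
For (S2), note that the moving blocks are distinct affine functions of $z$, since $a\ne a'$, $b\ne b'$ and $a+sb\ne a'+sb'$ for all $s$.

\section{Decomposing partite graphs}

Call $S\subseteq K$ \emph{balanced} if, for every $i$ and $v\in V_i$, the degree $d_S(v,V_j)$ is the same for all $j\ne i$.

\begin{lemma}\label{lem:partite}
Let $N\ge k^{15}$ be a power of $p$. Let $S\subseteq K$ be balanced, with $d_S(v,V_j)\le\eps N$ for all $v$ and $j$. Then $K-S$ has a $K_k$-decomposition.
\end{lemma}

\begin{proof}
\emph{Step 1: Spreading out $S$.}
Identify each $V_i$ with $\Gamma$ by an independent uniformly random bijection. Consider a line which is not the line of a vertex of $V_j$, and reveal all bijections except the $j$th. Let $\cT$ be a set of at most $m$ blocks on this line, determined by what has been revealed. Let $i\ne j$ and $t:=\lceil6\eps m\rceil$. The probability that at least $t$ blocks of $\cT$ contain an edge of $S[V_i,V_j]$ is at most
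\[
\binom{|\cT|}{t}\frac{(\eps N)^t}{N(N-1)\cdots(N-t+1)}\le\frac{(\eps m)^t}{t!}\le2^{-t}.
\]

A line is the line of at most one vertex. So taking $m=N$ shows that, with high probability, for every line and pair of parts, at most $6\eps N$ blocks on the line contain an edge of $S$ between these parts. Given a line and two different pairs of parts, we can choose $j$ as above in exactly one of the pairs. Taking $m=6\eps N$ then shows that, with high probability, at most $36\eps^2N$ blocks on the line contain edges of $S$ for both pairs. The union bounds are valid since $\eps^2N\ge N^{1/3}$.

Call a block \emph{crowded} if it contains at least two edges of $S$. We may now fix the bijections so that every line has at most $3k^2\eps N$ blocks containing an edge of $S$, and at most $5k^4\eps^2N\le\eps N$ crowded blocks.

Let $\cD$ consist of the crowded blocks together with a random set of blocks, each chosen with probability $2\eps$. We may assume that every line has between $\eps N$ and $4\eps N$ blocks of $\cD$. For $v\in V_i$, let $r(v)$ be the number of blocks of $\cD$ containing $v$, minus $d_S(v,V_j)$ for any $j\ne i$. Then $0\le r(v)\le4\eps N$. As $S$ is balanced, $h:=\sum_{v\in V_i}r(v)$ is independent of $i$. Choose $h\le4\eps N^2$ tuples in $V_1\times\dots\times V_k$ so that each $v$ occurs in $r(v)$ of them.

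\emph{Mark} the blocks of $\cD$ and all blocks containing an edge of $S$. Let $\lambda:=Ak^2\eps$, where $A$ is a large absolute constant and $c_0$ is small in terms of $A$. In Steps 2 and 3 we make a sequence of choices, each uniformly at random among the allowed options, and mark further blocks. We abort if some line has more than $\lambda N$ marked blocks.

\smallskip
\emph{Step 2: Cancelling the degrees.}
For each tuple $(b_1,\dots,b_k)$ we choose blocks $X_1,\dots,X_k$ in turn. Let $x_i$ be the vertex of $X_i$ in $V_i$. The \emph{new edges} at stage $i$ join $b_i$ to the vertices of $X_i$ outside $V_i$, and $x_i$ to $x_1,\dots,x_{i-1}$. We allow $X_i$ if it and the blocks containing these new edges are distinct and unmarked, and we then mark them all.

If $X_i$ is uniform among all blocks, then the block of each new edge is uniform on the line of its previously chosen end. Two of the blocks in question coincide only if $x_i=b_i$, or $X_i$ contains some $x_l$ with $l<i$, or $x_i\in[x_l,x_{l'}]$ for some $l<l'<i$. So the proportion of forbidden options is at most $2k\lambda+k^2/N\le1/2$.

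The \emph{new cliques} of the tuple are $\{x_1,\dots,x_k\}$ and, for each $i$, the clique obtained from $X_i$ by replacing $x_i$ with $b_i$. Let $\mathcal X$ be the set of all chosen blocks $X_i$, let $\mathcal Q$ be the set of all new cliques, and put
\begin{equation}\label{eq:J}
J:=\sum_{B\in\cD\cup\mathcal X}B-\sum_{Q\in\mathcal Q}Q-S.
\end{equation}
All entries of $J$ lie in $\{0,\pm1\}$. Its positive edges are the edges of blocks of $\cD$ which are not in $S$, and the edges of each $X_i$ at $x_i$. Its negative edges are the new edges and the edges of $S$ not in blocks of $\cD$. The negative edges lie in distinct marked blocks outside $\cD\cup\mathcal X$. By the definition of $r$, each vertex sends equally many positive and negative edges to each part. Each part meets $O(k\eps N^2)$ edges of $J$.

\smallskip
\emph{Step 3: Splitting $J$ into quadrilaterals.}
Decompose each $J[V_i,V_j]$ into closed trails $u_0u_1\dots u_{2m-1}u_0$, with $m\ge2$, in which $u_tu_{t+1}$ has sign $(-1)^t$. For each trail introduce nodes $w_0,\dots,w_{2m-1}$, where $w_t$ is to be placed in whichever of $V_i,V_j$ does not contain $u_t$. Take the alternately signed $4$-cycles
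\begin{align*}
&u_tu_{t+1}w_{t+1}w_t&&(0\le t<2m),&&\text{with sign $(-1)^t$ on $u_tu_{t+1}$},\\
&w_tw_{t+1}w_{2m-2-t}w_{2m-1-t}&&(0\le t\le m-2),&&\text{with sign $-(-1)^t$ on $w_tw_{t+1}$}.
\end{align*}
Call an edge of these cycles \emph{inner} if it is incident to some $w_t$. Every inner edge occurs twice, with opposite signs, so the cycles sum to the signed trail. Each $w_t$ lies in at most four edges and four cycles.

We place the nodes $w_t$ one at a time. A position is allowed if
\begin{itemize}
\item it differs from the position of every placed node at distance two (the $u_t$ count as placed);
\item the blocks containing the edges from $w_t$ to placed nodes are unmarked;
\item every quadrilateral that it completes is proper.
\end{itemize}
We then mark these blocks. By the first condition for earlier nodes, these blocks are distinct, and the third condition excludes at most $4p$ positions. So at most $4\lambda N+O(p)\le N/2$ positions are forbidden.

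If the process does not abort, it writes $J$ as a sum of proper quadrilaterals whose fixed blocks are distinct, marked and outside $\cD\cup\mathcal X$.

\smallskip
\emph{Step 4: The process does not abort.}
The implied constants in this step do not depend on $A$. At every choice at least half of the options are allowed, so conditional probabilities are at most twice those for a uniform choice.

Fix $v\in V_i$. The blocks of $\cD$, the graph $S$ and the occurrences of $v$ in tuples account for $O(k\eps N)$ edges of $J$ at $v$. Each chosen block contains $v$ with probability at most $2/N$. It then contributes at most $2k$ edges at $v$ if it is one of the $h$ blocks $X_i$, and two edges otherwise. Each occurrence of $v$ on a trail contributes one inner edge. Each of the $O(k\eps N^2)$ nodes placed in $V_i$ lands on $v$ with probability at most $2/N$, and then contributes at most four. By Lemma~\ref{lem:conc}, with high probability
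\begin{equation}\label{eq:deg}
\text{every vertex lies in $O(k\eps N)$ edges of $J$ and inner edges.}
\end{equation}

Now fix a line $\ell$. Steps 2 and 3 mark $O(k^2\eps N^2)$ blocks, at most $2k$ at a time. Under a uniform choice, each is uniform either among all blocks or on the line of an end of its edge. By~\eqref{eq:deg}, that line is $\ell$ for only $O(k\eps N)$ blocks. Every other block falls on $\ell$ with probability at most $2/N$. By Lemma~\ref{lem:conc} and Step 1, with high probability every line has $O(k^2\eps N)$ marked blocks. So for large $A$ there is an outcome which does not abort and satisfies~\eqref{eq:deg}. Fix one.

\smallskip
\emph{Step 5: Choosing disjoint switches.}
For each quadrilateral $Z$, choose the parameter $z_Z$ of its switch uniformly and independently. Fix a block $B$. By~\eqref{eq:deg}, $O(k^2\eps N)$ quadrilaterals have a corner in $B$. Each line through $B$ has at most $\lambda N$ fixed blocks. So by (S1) the expected number of moving blocks equal to $B$ is at most
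\[
O(pk^2\eps)+(p+1)\lambda=O(k\lambda).
\]

For each $Z$, consider the event that one of its moving blocks is marked or two of them coincide. By (S1) and (S2), this has probability at most $6p\lambda+18p^2/N$. For each pair of quadrilaterals, consider the event that they have a moving block in common. The events involving a given $z_Z$ have total probability
\[
O(k^2\lambda+k^2/N)=O(Ac_0)\le1/16.
\]
By the local lemma we can avoid all these events. The switches are then disjoint sets of distinct blocks outside $\cD\cup\mathcal X$.

Start with the set of all blocks. Delete $\cD\cup\mathcal X$, add $\mathcal Q$, and replace each switch by the cliques given by Lemma~\ref{lem:switch}. By~\eqref{eq:J}, the resulting cliques sum to
\[
K-\sum_{B\in\cD\cup\mathcal X}B+\sum_{Q\in\mathcal Q}Q+J=K-S.\qedhere
\]
\end{proof}

\section{Approximate decompositions}\label{sec:approx}

We first deal with complete graphs.

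\begin{lemma}\label{lem:base}
For every $s$, $K_s$ has a packing whose leftover has maximum degree at most $k^2s^{2/3}$.
\end{lemma}

\begin{proof}
We use induction on $s$. For $s\le k^3$ the empty packing will do. Otherwise choose a prime $m\in[s/k,s/k+(s/k)^{2/3}]$, add $km-s\le k^{1/3}s^{2/3}$ dummy vertices, and split the vertices into $k$ parts of size $m$. Decompose the edges between the parts into blocks over $\F_m$, as in Section~\ref{sec:switch}, and pack each part inductively. Discard the cliques containing dummies. Each real vertex loses at most one clique per dummy, so its leftover degree is at most $k^2m^{2/3}+k^{4/3}s^{2/3}\le k^2s^{2/3}$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $G$ be a graph on $n\ge k^{30}$ vertices with $\bar d(G)\le\eps n/2$. Then $G$ has a packing whose leftover has maximum degree at most $k^3n^{5/6}$.
\end{lemma}

\begin{proof}
Let $N$ be a power of $p$ in $[\sqrt n,2k\sqrt n]$. Add fewer than $N$ dummy vertices, adjacent to everything, so that there are $sN$ vertices for some integer $s$. Apply Lemma~\ref{lem:partition} to the complement $H$ of this graph. We can choose integers $r(v)$ with
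\[
\rho(v)+2N^{2/3}\le r(v)\le\rho(v)+6N^{2/3}\le\eps N
\]
whose sum over every class is $\lfloor N\bar\rho+4N^{5/3}\rfloor$.

Consider two classes and let $H'$ be the subgraph of $H$ between them. Among all bipartite multigraphs $F$ between these classes with degrees $r(v)-d_{H'}(v)\in[N^{2/3},7N^{2/3}]$, choose one minimising $\sum_e\max\{F(e)+H'(e)-1,0\}$. Suppose that $xy$ is a multiple edge of $F+H'$. At most $14\eps N^{5/3}<e(F)$ edges of $F$ meet a neighbour of $x$ or $y$ in $F+H'$. Take any other edge $x'y'$ of $F$, with $x'$ in the class of $x$. Replacing $xy,x'y'$ by $xy',x'y$ contradicts minimality. So $F+H'$ is simple, and its degrees are the numbers $r(v)$.

Delete these graphs $F$ for all pairs of classes. By Lemma~\ref{lem:partite}, the remaining $k$-partite graph on any $k$ classes has a $K_k$-decomposition. Use one such decomposition for each clique in the packing of $K_s$ from Lemma~\ref{lem:base}, and discard the cliques containing dummies. The leftover degrees are at most
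\[
N+k^2s^{2/3}N+7sN^{2/3}+kN\le k^3n^{5/6}.\qedhere
\]
\end{proof}

\section{Balancing}\label{sec:balance}

We now prove Theorem~\ref{thm:main} for special values of $n$.

\begin{lemma}\label{lem:special}
Let $N\ge k^{120}$ be a power of $p$. Every $K_k$-divisible graph $G$ on $kN$ vertices with $\bar d(G)\le\eps kN/4$ has a $K_k$-decomposition.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:partition} to the complement of $G$ to obtain parts $V_1,\dots,V_k$. Let $K$ be the complete $k$-partite graph on these parts and let $S$ consist of its edges not in $G$. By Lemma~\ref{lem:approx}, each $G[V_i]$ has a packing with leftover degrees at most $\Delta:=k^3N^{5/6}$. Let $L$ be the union of the leftovers, and put
\[
M:=k^3\Delta N,\qquad y:=\lceil kM\rceil,\qquad x:=\binom k2y.
\]

From each packing, \emph{release} $(k-1)y$ cliques so that no vertex is in more than $\lceil4k^3y/N\rceil$ of them. This can be done greedily. Indeed, at most $N/4k$ vertices of $V_i$ reach the limit, and these lie in at most $N^2/4k(k-1)$ of the at least $N^2/2k(k-1)$ cliques in the packing.

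Let $I$ be the union of $L$ and the released cliques. Then $I$ has maximum degree $O(k^2x/N)$, and $K-S+I$ is $K_k$-divisible. It suffices to decompose this graph.

Each edge of $I[V_i]$ will receive a \emph{colour} $j\ne i$, and then has \emph{type} $(i,j)$. We will extend it to a clique, also said to have type $(i,j)$, by adding one vertex from each $V_l$ with $l\notin\{i,j\}$. We call these $k-2$ positions \emph{slots of type $(i,j)$}. Let $Y$ be the multigraph formed by $S$ and the edges of these cliques that lie in $K$. Our aim is to make $Y$ balanced and simple.

\smallskip
\emph{Step 1: Choosing the colours.}
The vector $m:=(e_Y(V_s,V_t))_{s<t}$ depends only on the colours. View it as a weighting of the complete graph on $[k]$. Write $e_{st}$ for a unit vector, $\one$ for the all-ones vector, and $\sigma_s:=\sum_{t\ne s}e_{st}$. An edge of type $(i,j)$ contributes
\[
\tau_{ij}:=\one+\sigma_i-\sigma_j-e_{ij}
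\]
to $m$. Since $K$ is $K_k$-divisible, so is $S-I$, and hence so is $Y$, however the slots are filled. Thus the degrees of $m$ are divisible by $k-1$, and its average entry $\mu$ is an integer.

In each part, give each of the $k-1$ available colours to all edges of $y$ released cliques. Colour $L$ arbitrarily. The released cliques contribute $x\sum_{i\ne j}\tau_{ij}$, which is a multiple of $\one$. Also $|e_S(V_s,V_t)-N\bar\rho|\le2N^{5/3}$. Hence $m':=m-\mu\one$ satisfies $\|m'\|=O(M)$.

Changing the type of an edge from $(i,j)$ to $(i,j')$ adds
\[
\sigma_j-\sigma_{j'}+e_{ij}-e_{ij'}
\]
to $m'$. This vector has norm at most $2k$. Its degree is $k-1$ at $j$, $-(k-1)$ at $j'$ and zero elsewhere. So $O(M/k)$ changes make all degrees of $m'$ zero, while keeping $\|m'\|=O(M)$.

For distinct $i,i',j,j'$, the two changes $(i,j)\to(i,j')$ and $(i',j')\to(i',j)$ together add the alternating $4$-cycle $e_{ij}-e_{ij'}+e_{i'j'}-e_{i'j}$. Use $4$-cycles $st12$ to clear the entries of $m'$ with $s,t\ge3$, and then $4$-cycles $s132$ to clear those at each $s\ge4$. What remains is supported on a triangle and has zero degrees, so it vanishes. Thus recolouring $O(M)$ released edges makes $m=\mu\one$. There are enough of these edges, and each type now occurs $x\pm O(M)$ times.

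\smallskip
\emph{Step 2: Filling the slots.}
Fix $l$, and consider vectors indexed by $[k]\setminus\{l\}$, with unit vectors $f_t$. For $v\in V_l$, let $a_v$ be the vector $(d_S(v,V_t))_t$ plus $\one-f_j$ for each edge of $I$ of colour $j$ at $v$. The vector of degrees of $v$ in $Y$ is $a_v$ plus $\one+f_i-f_j$ for each slot of type $(i,j)$ filled by $v$. Call $f_i-f_j$ the \emph{value} of such a slot.

The entries of $a_v$ sum to $d_S(v)+(k-2)d_I(v)\equiv0\pmod{k-1}$, so their average $\bar a_v$ is an integer. For $Y$ to be balanced, it suffices that the values of the slots filled by each $v$ sum to $\nu_v:=\bar a_v\one-a_v$. Since $m=\mu\one$,
\begin{equation}\label{eq:slots}
\text{the values of all slots in $V_l$ sum to }\sum_{v\in V_l}\nu_v.
\end{equation}

In the original colouring, a released clique of colour $j$ containing $v$ contributes $\sum_{t\ne j,l}(f_j-f_t)$ to $\nu_v$. For each such clique, give $v$ one slot of each type $(j,t)$. This uses $ky$ slots of each type. The rest $\nu'_v$ of $\nu_v$ is an integer vector with sum zero, arising from $S$, $L$ and the recolouring. Therefore
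\[
\|\nu'_v\|=O(k^2x/N)\quad\text{and}\quad\sum_{v\in V_l}\|\nu'_v\|=O(M).
\]
Give $v$ a further $\|\nu'_v\|/2$ slots with total value $\nu'_v$. Enough are available, since $ky+O(M)\le x/2$.

View a slot of type $(i,j)$ as an arc from $i$ to $j$. By~\eqref{eq:slots}, the unfilled slots have total value zero, so they split into at most $2k^2x$ directed cycles. Distribute these cycles as evenly as possible among the vertices of $V_l$.

After doing this for every $l$, the multigraph $Y$ is balanced, and
\begin{equation}\label{eq:load}
\text{each vertex is in $O(k^2x/N)$ cliques of each type.}
\end{equation}
In particular, $d_Y(v,V_t)\le\eps N/4+N^{2/3}+O(k^4x/N)\le\eps N$ for all $v$ and $t$.

\smallskip
\emph{Step 3: Removing multiple edges.}
Exchanging the vertices in two slots of the same type and part preserves these properties. Among all fillings obtainable in this way, choose one minimising $\sum_e\max\{Y(e)-1,0\}$. Suppose that $Y$ has a multiple edge. It lies in one of our cliques $Q$, and has an end $v$ which fills a slot of $Q$.

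We look for a clique $Q'$ of the same type, with vertex $v'$ in the corresponding slot, such that in $Y$ the vertex $v'$ has no neighbour in $Q-v$ and $v$ has no neighbour in $Q'-v'$. It suffices that $Q'$ avoids a set of at most $2k\eps N$ vertices. By~\eqref{eq:load} this excludes $O(k^3\eps x)<x/2$ cliques, so $Q'$ exists. Exchanging $v$ and $v'$ contradicts minimality.

Hence $Y$ is simple. Removing our cliques from $K-S+I$ leaves $K-Y$, which has a $K_k$-decomposition by Lemma~\ref{lem:partite}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By~\cite[Theorem~1.2]{BKLO}, for each $k$ there are $\gamma_k>0$ and $n_k$ such that every $K_k$-divisible graph on $n\ge n_k$ vertices with minimum degree at least $(1-\gamma_k)n$ has a $K_k$-decomposition. So by adjusting $c$ and $C$ we may assume that $k$ is large. Let $G$ be $K_k$-divisible, with $n\ge k^{1000}$ vertices and $\bar d(G)\le\eps n/20$.

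Choose a power $N$ of $p$ such that $u:=kN\in[n/k^7,2n/k^6]$. By taking a random set, we find $U\subseteq V(G)$ of size $u$ in which every vertex of $G$ has at most $\eps u/10$ non-neighbours. Let $W:=V(G)\setminus U$. We will cover all edges meeting $W$ while using few edges of $G[U]$.

Put $\theta:=k^{-14}$. Let $R$ contain each edge of $G[W,U]$ independently with probability $\theta$, and write $R(w)$ for the neighbourhood of $w$ in $R$. We may assume that, for all distinct $w,w'\in W$ and all $v\in U$,
\begin{itemize}
\item[(R1)] $|R(w)|\ge2\theta u/3$, and $R$ has maximum degree at most $3\theta n/2$;
\item[(R2)] $\theta^2u/2\le|R(w)\cap R(w')|\le3\theta^2u/2$;
\item[(R3)] $v$ has at most $\theta u/k^4$ non-neighbours in $R(w)$, and at most $\theta^2u/k^4$ in $R(w)\cap R(w')$.
\end{itemize}
By Lemma~\ref{lem:approx}, $G-R-G[U]$ has a packing whose leftover $L$ has maximum degree at most $\Delta:=k^3n^{5/6}$.

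Extend each edge $ww'$ of $L[W]$ in turn to a clique, by choosing $k-2$ vertices one at a time from $R(w)\cap R(w')$. We use only uncovered edges, and avoid vertices of $U$ which are already in at least $n^{9/10}$ of these cliques. There are at most $k\Delta n^{1/10}$ such vertices. By (R3), each choice excludes at most
\[
k\Delta n^{1/10}+2k\Delta+2k^2n^{9/10}+\theta^2u/k^3<\theta^2u/2
\]
vertices, so this is possible by (R2).

For $w\in W$, let $U_w\subseteq U$ be the set of vertices joined to $w$ by an edge which is still uncovered. Then $k-1$ divides $|U_w|$, and $U_w$ differs from $R(w)$ in at most $k\Delta$ vertices. Hence $|U_w|\ge\theta u/2$, and $|U_w\cap U_{w'}|\le2\theta^2u$ for $w\ne w'$. Each vertex of $U$ is in at most $2\theta n$ of the sets $U_w$. The graph $G'$ of uncovered edges satisfies $\bar d(G'[U_w])\le\theta u/k^3$.

We now find edge-disjoint $K_{k-1}$-factors of the graphs $G'[U_w]$, following~\cite[Lemma~10.7]{BKLO}. Treat the vertices $w$ in turn, and abort if the factors chosen so far form a graph with maximum degree more than $\theta u/k^3$ inside $U_w$. Otherwise the Hajnal--Szemer\'edi theorem~\cite{HS} gives $t:=\lfloor\theta u/k^3\rfloor$ edge-disjoint $K_{k-1}$-factors in the unused part of $G'[U_w]$, since
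\[
2\theta u/k^3+kt\le|U_w|/(k-1).
\]
Choose one of them uniformly at random.

Fix $w$ and $v\in U_w$. For each $w'\ne w$ with $v\in U_{w'}$, the factor chosen for $w'$ has at most $k$ edges from $v$ to $U_w$. The conditional expectation of this number is at most $2\theta^2u/t\le4k^3\theta$. These expectations sum to at most $8k^3\theta^2n\le\theta u/2k^3$. So by Lemma~\ref{lem:conc} and a union bound, with positive probability we never abort.

Adding each $w$ to the cliques of its factor covers all remaining edges meeting $W$. The uncovered edges now form a $K_k$-divisible graph $G''$ on $U$ with
\[
\bar d(G'')\le\eps u/10+2kn^{9/10}+2k\theta n\le\eps u/4.
\]
Lemma~\ref{lem:special} completes the decomposition.\qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We take $C'$ large, so $\eta\le1/20$ implies that $k\ge100\log n$. Fix a set $U$ of $u:=\lfloor n/2\rfloor$ vertices of $K_n$, and a multiple $d$ of $k(k-1)$ with $\eta n/3\le d\le\eta n/2$.

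Replacing each vertex of $K_{d,d}$ by a pair, and each edge by one of the two perfect matchings between the corresponding pairs, gives $2^{d^2}$ different $d$-regular graphs on $4d$ labelled vertices. Fix $\lfloor n/8d\rfloor$ disjoint sets of size $4d$ outside $U$, and delete from $K_n$ one such graph on each set. This gives a family $\mathcal G$ of $K_k$-divisible graphs with minimum degree at least $(1-\eta)n$, where
\begin{equation}\label{eq:many}
\log_2|\mathcal G|\ge dn/16\ge\eta n^2/48.
\end{equation}
In each of them, every vertex of $U$ is adjacent to all other vertices.

We show that any $K_k$-decomposition of any $G\in\mathcal G$ can be encoded, without knowledge of $G$, in $O(n^2(\log n)^2(\log k)/k^2)$ bits. As a decomposition determines its graph, this and~\eqref{eq:many} prove the theorem.

\smallskip
\emph{Exceptional cliques.}
For a clique $B$ of the decomposition, put $x_B:=|B\cap U|$. There are at most $n(n-1)/k(k-1)$ cliques, and
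\[
\sum_Bx_B=\frac{u(n-1)}{k-1},\qquad\sum_Bx_B(x_B-1)=u(u-1).
\]
Therefore
\[
\sum_B\Big(x_B-\frac{ku}n\Big)^2\le u(u-1)+\frac{u(n-1)}{k-1}-\frac{k(n-1)}{(k-1)n}u^2\le\frac{n^2}k.
\]
Call $B$ \emph{exceptional} if $x_B<k/4$, and \emph{ordinary} otherwise. There are $O(n^2/k^3)$ exceptional cliques. We record them in full, using $O(n^2(\log n)/k^2)$ bits.

\smallskip
\emph{An initial sample.}
Let $r\ge0$ be maximal with $2^{-r}k\ge100\log n$. Put $U_{-1}:=V(K_n)$ and $U_0:=U$. For $1\le i\le r$, obtain $U_i$ from $U_{i-1}$ by keeping each vertex with probability $1/2$. By Chernoff's bound we may assume that, for all $0\le i\le r$ and all ordinary $B$,
\[
|U_i|\le2^{-i}n\quad\text{and}\quad2^{-i}k/8\le|B\cap U_i|\le2^{1-i}k.
\]
Record the sets $U_i$, number the ordinary cliques, and record their intersections with $U_r$. This takes $O(n^2(\log n)^2/k^2)$ bits.

\smallskip
\emph{Recovering the other vertices.}
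Suppose that we know the intersections of the ordinary cliques with $U_i$, where $0\le i\le r$, and let $v\in U_{i-1}\setminus U_i$. The cliques containing $v$ partition $U_i$. Say that two cliques \emph{clash} if they share a vertex of $U_i$.

An ordinary clique not containing $v$ clashes with at least $2^{-i}k/8$ distinct cliques containing $v$, because two cliques share at most one vertex. Select each clique containing $v$ with probability $\pi:=24\cdot2^i(\log n)/k$. A given ordinary clique avoiding $v$ clashes with no selected clique with probability at most $n^{-3}$. So there is a set $T_v$ of at most $2\pi n/(k-1)$ cliques containing $v$ such that every ordinary clique avoiding $v$ clashes with a member of $T_v$.

Record the numbers of the cliques in $T_v$. An ordinary clique outside $T_v$ contains $v$ if and only if it clashes with no member of $T_v$, and this can be tested from what is known. Thus $O(2^in(\log n)^2/k^2)$ bits determine which cliques contain $v$.

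There are at most $2^{1-i}n$ such vertices $v$. So $O(n^2(\log n)^2/k^2)$ bits determine all intersections with $U_{i-1}$. After $r+1=O(\log k)$ rounds the whole decomposition is known.\qed

\end{document}
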